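\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\rdim}{rdim}
\DeclareMathOperator{\diam}{diam}
\def\XX{{\mathcal X}}
\def\YY{{\mathcal Y}}
\def\ZZ{{\mathbb Z}}
\numberwithin{equation}{section}

\title[Higson coronas and infinite asymptotic dimension]{Finite-dimensional Higson coronas and infinite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Higson corona of a proper metric space $X$ has covering dimension $\asdim(X)$ whenever $\asdim(X)$ is finite. Dranishnikov asked whether the two dimensions always agree. Dydak and Mitra recast this question in terms of spheres being large scale absolute extensors of $X$. We show that the answer is negative. There is a connected graph of bounded degree with infinite asymptotic dimension whose Higson corona has dimension $1$, the least possible value. There are also a finitely generated group and a finitely presented group of infinite asymptotic dimension whose coronas have dimension at most $2$ and at most $6$, respectively. In the positive direction, the two dimensions agree for all proper spaces of straight finite decomposition complexity.
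\end{abstract}

\maketitle

\section{Introduction}

There are two natural candidates for the large scale dimension of a proper metric space $X$. One is Gromov's \textbf{asymptotic dimension} $\asdim(X)$, defined by uniformly bounded covers. The other is the covering dimension of the \textbf{Higson corona} $\nu(X)$, the remainder of the compactification determined by bounded slowly oscillating functions. Dranishnikov, Keesling and Uspenskij \cite{DKU} proved that $\dim(\nu(X))\le\asdim(X)$, and Dranishnikov \cite{Dr} proved equality for $\asdim(X)<\infty$. He asked whether a space of infinite asymptotic dimension can have a finite-dimensional corona \cite[\S10]{Dr}. The corona of such a space cannot be zero-dimensional \cite{BCZ}. The general question is recorded as open in \cite{BCZ,DM,Si}, and we know of no solution since.

Dydak and Mitra \cite{DM} call $K$ a \textbf{large scale absolute extensor} of $X$ if every slowly oscillating function from a subset of $X$ to $K$ has a slowly oscillating extension over $X$. They showed that, for proper $X$, the sphere $S^n$ has this property exactly when $\dim(\nu(X))\le n$. Their main theorem says that, for metric spaces of finite asymptotic dimension, $S^n$ has this property exactly when $\asdim(X)\le n$. The present paper shows that the finiteness hypothesis can be weakened but cannot be removed, even for finitely presented groups. We prove the following.

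\begin{enumerate}
\item[1.] There is a connected graph $X$ of bounded degree with $\dim(\nu(X))=1$ and $\asdim(X)=\infty$ (Theorem \ref{graph}). The circle is even a Lipschitz extensor of $X$, which answers a question of Brodskiy, Dydak, Higes and Mitra \cite{BDHM}.
\item[2.] There is a finitely generated group $\Gamma$ with $\dim(\nu(\Gamma))\le2$ and $\asdim(\Gamma)=\infty$ (Theorem \ref{fg}). It embeds in a finitely presented group $E$ with $\dim(\nu(E))\le6$ (Theorem \ref{fp}).
\item[3.] The theorem of Dydak and Mitra holds for all metric spaces of straight finite decomposition complexity, in particular for those with asymptotic property C (Theorem \ref{sfdc}).
\end{enumerate}

The examples rest on one observation. On an expander, a slowly varying function with finite-dimensional compact range is nearly constant outside a set of small density. In a sparse random graph, every set of small density is one-dimensional at the relevant scale. So extension problems only involve the one-dimensional parts of the graph, while expansion forces the asymptotic dimension to be infinite.

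Several ingredients come from earlier work. The local sparsity of random graphs, and the long unbranched paths that it forces, were used to study embeddings in \cite{ALNRRV} and \cite{MN}. The extraction of an expander from a locally sparse graph follows Krivelevich \cite{Kr}. Our union and tree lemmas are modeled on those of Bell and Dranishnikov \cite{BD} for asymptotic dimension. The group $\Gamma$ comes from Osajda's labelling theorem \cite{Os}, and Sledd \cite{Sl} earlier used a geodesic spanning tree to bound the dimension of classical $C'(1/6)$ groups. Expanders with an edge bound on small sets also appear, for an operator-algebraic purpose, in the recent construction of a non-exact group by Zhao and Dong \cite{ZD}.

\section{Basic concepts}

\subsection{Colorings}
Replacing a metric $d$ by $\lceil d\rceil$ does not change the coarse type, so we assume that metrics take integer values. In particular, nearest points exist. A graph is identified with its vertex set and carries the path metric. We write $B(x,r)$ and $N_r(A)$ for closed balls and closed neighborhoods. The \textbf{$r$-components} of a set are the classes of points joined within the set by chains with steps at most $r$. Logarithms are to base $2$ unless indicated.

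\begin{Definition}
An \textbf{$m$-coloring} of $X$ is a function $c$ from $X$ to a set of $m$ colors. A coloring $c'$ is an \textbf{$s$-shift} of $c$ if $c'(x)\in c(B(x,s))$ for every $x$. We write $X\in P_n(m,r,s)$ if every $m$-coloring of $X$ has an $s$-shift that takes at most $n+1$ values on each set of diameter at most $r$.
\end{Definition}

\begin{Definition}
The \textbf{recoloring dimension} $\rdim(\XX)$ of a family $\XX$ of metric spaces is the least $n\ge0$ with the following property: for all $m,r$ there is $s$ such that every member of $\XX$ is in $P_n(m,r,s)$. It is $\infty$ if there is no such $n$. We put $\rdim(X)=\rdim(\{X\})$.
\end{Definition}

An \textbf{$(n,r,s)$-partition} of $X$ is a partition into sets of diameter at most $s$ such that each set of diameter at most $r$ meets at most $n+1$ parts. By a standard form of the definition, $\asdim(X)\le n$ if and only if for every $r$ there is an $(n,r,s)$-partition for some $s$. Given such a partition and a coloring, we may give each part the color of one of its points. Hence $X\in P_n(m,r,s)$ for all $m$, and $\rdim(X)\le\asdim(X)$.

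\begin{Lemma}\label{perm}
\begin{itemize}
\item[a.] If the members of $\XX$ coarsely embed in members of $\YY$ with common control functions, then $\rdim(\XX)\le\rdim(\YY)$. Every subspace of a space in $P_n(m,r,s)$ is in $P_n(m,r,2s)$.
\item[b.] A union of sets in $P_n(m,r,s)$ at mutual distances greater than $r$ is in $P_n(m,r,s)$.
\item[c.] Let $X=Y\cup Z$ and $\rho=3r+2s$. If $Y\in P_n(m,3r,s)$ and $Z\in P_n(m,3\rho,s')$, then $X\in P_n(m,r,s+s'+r+\rho)$.
\end{itemize}
\end{Lemma}

\begin{proof}
a) Let $f\colon X\to Y$ be the embedding. Choose $p\colon Y\to X$ so that $f(p(y))$ is a point of $f(X)$ nearest to $y$. Given a coloring $c$ of $X$, let $c'$ be an $s$-shift of $c\circ p$. Then $c'(f(x))=c(p(y))$ for some $y\in B(f(x),s)$, and $d(f(p(y)),f(x))\le2s$. So $c'\circ f$ is a shift of $c$ by a controlled amount. Since $f$ sends sets of diameter at most $r$ to sets of controlled diameter, both claims follow.

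b) Recolor each of the sets separately.

c) Every $m$-coloring of $X$ has an $(s+r)$-shift with at most $n+1$ colors on each set of diameter at most $r$ that meets $Y$. To get it, recolor $Y$ at scale $3r$, give each point of $N_r(Y)$ the new color of a nearest point of $Y$, and leave the other points alone. Apply this first to $Z$ and $\rho$, obtaining $c_1$. Then apply it to $Y$ and $r$, obtaining an $(s+r)$-shift $c_2$ of $c_1$. If $\diam(T)\le r$ and $T$ misses $Y$, then $N_{s+r}(T)$ meets $Z$ and has diameter at most $\rho$. Hence $c_2(T)\subset c_1(N_{s+r}(T))$ has at most $n+1$ elements.
\end{proof}

\subsection{Spheres and the Higson corona}
A cover has \textbf{dimension} at most $n$ if no point lies in more than $n+1$ of its elements. Its \textbf{Lebesgue number} is the supremum of those $r$ for which every $r$-ball lies in an element. We use the following result.

\begin{Theorem}[{\cite[Corollaries 5.2 and 7.2]{DM}}]\label{DMthm}
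For a metric space $X$ and $n\ge0$ the following conditions are equivalent:
\begin{itemize}
\item[a.] $S^n$ is a large scale absolute extensor of $X$.
\item[b.] For every $r$ there is $t$ such that each $(n+2)$-element cover of $X$ with Lebesgue number greater than $t$ has a refinement of dimension at most $n$ with Lebesgue number greater than $r$.
\end{itemize}
If $X$ is proper, they are equivalent to $\dim(\nu(X))\le n$.
\end{Theorem}

\begin{Lemma}\label{covers}
If $X\in P_n(m,2\rho,s)$, then every $m$-element cover with Lebesgue number greater than $s+\rho$ has a refinement of dimension at most $n$ with Lebesgue number at least $\rho$.
\end{Lemma}

\begin{proof}
Given the cover $\{U_j\}$, choose $c$ with $B(x,s+\rho)\subset U_{c(x)}$. Let $c'$ be an $s$-shift of $c$ with at most $n+1$ colors on every $\rho$-ball. The sets $N_\rho(c'^{-1}(j))\subset U_j$ form the required refinement.
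\end{proof}

\begin{Proposition}\label{dictionary}
$S^n$ is a large scale absolute extensor of $X$ if and only if $\rdim(X)\le n$. In particular, $\dim(\nu(X))=\rdim(X)$ for unbounded proper $X$.
\end{Proposition}

\begin{proof}
By Lemma \ref{covers}, $\rdim(X)\le n$ implies condition b of Theorem \ref{DMthm}. Conversely, assume that condition, fix $r$, and let $c$ be an $(n+2)$-coloring. For large $t$, independent of $c$, the cover by the sets $U_j=N_t(c^{-1}(j))$ has a refinement of dimension at most $n$ with Lebesgue number greater than $r$. By merging its elements we may take it to be $\{V_j\}$ with $V_j\subset U_j$. Choose $c'$ with $B(x,r)\subset V_{c'(x)}$. This is a $t$-shift of $c$. If $j$ occurs on $B(x,r)$, then $x\in V_j$. Thus $X\in P_n(n+2,r,t)$.

Now let $c$ be an $m$-coloring and let $I$ be a set of $n+2$ colors. By Lemma \ref{perm}a we may recolor the subspace $c^{-1}(I)$ so that no set of diameter at most $r$ carries all colors of $I$. The size of this shift depends only on $r$. A further $s$-shift preserves the property at scale $r-2s$. So we can treat the finitely many sets $I$ one after another, having chosen their scales in the reverse order.
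\end{proof}

\section{Locally sparse expanders}

In this section we construct the finite graphs from which all the examples are built. A graph is \textbf{$k$-sparse} if every set $U$ of its vertices spans at most $(1+1/k)|U|$ edges. Put $\theta=1+2^{-21}$.

\begin{Proposition}\label{expanders}
For every sufficiently large $N$ there is a connected graph $G$ such that:
\begin{itemize}
\item[a.] $2^{-11}N<|G|\le N$, and all degrees are at most $2^{10}$.
\item[b.] The girth of $G$ is finite and greater than $\frac16\log N$.
\item[c.] $|N_1(A)|\ge\theta|A|$ whenever $|A|\le|G|/2$.
\item[d.] For every integer $k\ge1$, each subgraph with at most $2^{-11k}N$ vertices is $k$-sparse.
\end{itemize}
\end{Proposition}

\begin{proof}
Take the random graph on $N$ vertices with edge probability $8/N$. For $1\le u\le2^{-11}N$ let $k$ be the largest integer with $u\le2^{-11k}N$, and put $j=\lfloor(1+1/k)u\rfloor+1$. The probability that some $u$ vertices span at least $j$ edges is at most
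\[
\binom Nu\binom{\binom u2}{j}\Big(\frac8N\Big)^j\le\Big(\frac{eN}u\Big)^u\Big(\frac{4eu}N\Big)^{(1+1/k)u}\le(16e^3\,2^{-11})^u<6^{-u}.
\]
So d fails with probability at most $1/5$.

With probability tending to $1$ there are at least $3.5N$ edges. The expected number of cycles of length at most $\frac16\log N$ is at most $\sqrt N$, so with probability tending to $1$ there are at most $N/4$ of them. Given that an edge is present, a specified endpoint has degree greater than $2^{10}$ with probability at most $8/2^{10}$, by Markov's inequality. So the expected number of edges with such an endpoint is at most $N/16$, and with probability at least $3/4$ there are at most $N/4$ of them. Fix a graph with all four properties. Delete the edges just counted and one edge from each short cycle. At least $3N$ edges remain.

Write $e(V)$ for the number of remaining edges spanned by $V$. Choose a minimal nonempty $V$ with $e(V)\ge2|V|+|V|^2/N$, and let $G$ be the graph it spans. Then $G$ contains a cycle, and d with $k=1$ gives $|V|>2^{-11}N$. Let $A\subset V$ be nonempty with $|A|\le|V|/2$. By minimality, the number of edges between $A$ and $V\setminus A$ is
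\[
e(V)-e(A)-e(V\setminus A)>2|A|\,|V\setminus A|/N>2^{-11}|A|.
\]
This gives connectedness and, with the degree bound, c.
\end{proof}

Iterating c, we see that
\begin{equation}\label{conc}
|A|\ge|G|/m\ \text{ and }\ a\ge\log_\theta m\quad\text{imply}\quad|N_a(A)|>|G|/2.
\end{equation}
In particular $\diam(G)\le2\lceil\log_\theta N\rceil$, which is at most a constant multiple of the girth.

\begin{Lemma}\label{feedback}
Let $L\ge1$ be an integer. A finite $6L$-sparse graph $H$ has a set $W$ of vertices at mutual distances at least $L$ such that $H\setminus W$ is a forest.
\end{Lemma}

\begin{proof}
We use induction on $|H|$. Components can be treated separately, a vertex of degree at most $1$ can be deleted, and for a cycle one vertex suffices. In the remaining case $H$, with $v$ vertices and $e$ edges, is a subdivision of a multigraph of minimum degree at least $3$, with $v'$ vertices and $e'$ edges. Then $e-v=e'-v'\ge e'/3$. If each edge of the multigraph were subdivided into fewer than $2L$ edges, we would have $e-v>e/(6L)\ge v/(6L)$, contrary to sparsity. So $H$ has a path, possibly closed, of length at least $2L$ whose interior vertices have degree $2$. Delete these vertices, apply the inductive hypothesis, and add a middle vertex of the path to $W$. The new vertex is at distance at least $L$ from the old ones, and the path creates no shortcut of length less than $L$.
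\end{proof}

\begin{Lemma}\label{sparse}
A finite $78r$-sparse graph $H$ has a $(1,r,12r)$-partition.
\end{Lemma}

\begin{proof}
Take $W$ from Lemma \ref{feedback} with $L=13r$, and root each tree of $H\setminus W$. Group the vertices of depth in $[kr,(k+1)r)$ according to their ancestor at depth $\max((k-1)r,0)$. This is a $(1,r,4r)$-partition of the forest in its own metric. For each $w\in W$, merge $w$ with all parts that meet the ball $B(w,2r)$ of $H$. The merged set lies in $B(w,6r)$, so different merged sets are disjoint.

Let $T$ have diameter at most $r$ in $H$. If $T$ is within distance $r$ of some $w\in W$, it lies in one merged set. Otherwise geodesics between its points avoid $W$. Then $T$ has diameter at most $r$ in the forest and meets at most two parts.
\end{proof}

\section{The circle as a large scale extensor}

We now show that the expanders of the previous section are one-dimensional with respect to colorings, and deduce the first example.

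\begin{Proposition}\label{key}
There is an absolute constant $C_0$ such that every graph $G$ as in Proposition \ref{expanders} is in $P_1(m,r,C_0(r+\log m))$ for all $m\ge2$ and $r\ge1$.
\end{Proposition}

\begin{proof}
Given an $m$-coloring, choose a color class $A$ with $|A|\ge|G|/m$ and call its color red. Put
\[
t=\lceil\log_\theta m\rceil+\lceil\log_\theta2^{858r}\rceil,\qquad U=G\setminus N_t(A).
\]
If $|U|\ge2^{-858r}|G|$, then \eqref{conc} applied to $A$ and to $U$ gives $d(A,U)\le t$, which is false. Since $858=11\cdot78$, the subgraph spanned by $U$ is therefore $78r$-sparse. By Lemma \ref{sparse} it has a $(1,r,12r)$-partition in its own metric.

Color red the set $N_t(A)$ and every part within distance $2r$ of it. Give each other part the original color of one of its points. The result is a $(t+14r)$-shift. Let $\diam(T)\le r$. If $T$ is within distance $r$ of $N_t(A)$, then all of $T$ is red. Otherwise geodesics between points of $T$ stay in $U$, so $T$ meets at most two parts and carries at most two colors.
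\end{proof}

\begin{Theorem}\label{graph}
There are a connected graph $X$ of bounded degree and a constant $C$ such that $\asdim(X)=\infty$ and
\[
X\in P_1(m,r,C(r+\log m))\qquad\text{for all }m\ge2,\ r\ge1.
\]
Consequently $S^1$ is a large scale absolute extensor of $X$, and $\dim(\nu(X))=1$.
\end{Theorem}

\begin{proof}
Take graphs $G_i$ as in Proposition \ref{expanders} with $|G_i|\to\infty$. Form $X$ by identifying one vertex of $G_i$ with the $i$-th vertex of a ray. Each $G_i$ is isometrically embedded.

Let $Z$ be the $3r$-neighborhood of the ray and $Y=X\setminus Z$. The sets $Y\cap G_i$ are at mutual distances greater than $3r$. By Proposition \ref{key} and Lemma \ref{perm}a,b we have $Y\in P_1(m,3r,s)$ with $s=O(r+\log m)$. Put $\rho=3r+2s$. Cut the ray into intervals of $3\rho$ vertices and pull them back to $Z$ under the nearest point projection. This gives a $(1,3\rho,3\rho+6r)$-partition of $Z$. Now Lemma \ref{perm}c gives the displayed bound.

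Suppose $\asdim(X)\le n$. Choose $r$ with $\theta^r>n+1$ and restrict an $(n,2r,s)$-partition of $X$ to $G_i$. For large $i$ the $r$-neighborhood in $G_i$ of each part $Q$ has at most $|G_i|/2$ points. Hence
\[
\theta^r|G_i|\le\sum_Q|N_r(Q)|\le(n+1)|G_i|,
\]
a contradiction.

Finally, recolorings show that $\rdim=0$ implies $\asdim=0$ for any space. Indeed, assume $P_0(2,r,s)$ and color $B(x,s)$ red and the rest blue. The resulting shift is red at $x$ and constant on $r$-components, so the $r$-component of $x$ lies in $B(x,2s)$. Thus $\rdim(X)=1$, and Proposition \ref{dictionary} applies.
\end{proof}

\begin{Corollary}
For every $n\ge1$ there is a connected graph of bounded degree with infinite asymptotic dimension and Higson corona of dimension exactly $n$.
\end{Corollary}

\begin{proof}
Join $X$ and $\ZZ^n$ at a vertex. Since $\dim(\nu(\ZZ^n))=n$ by \cite{Dr}, the claim follows from Lemma \ref{perm}a,c.
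\end{proof}

\begin{Remark}
The dependence on $m$ in Theorem \ref{graph} is optimal. Suppose a graph of bounded degree is in $P_n(m,r,s)$ with $s=o(\log m)$ for each fixed $r$. For large $m$, the greedy algorithm gives an $m$-coloring in which distinct points at distance at most $r+2s$ have different colors. In any $s$-shift, each $r$-component of a color class lies in one $s$-ball. So we obtain an $(n,r,2s)$-partition, and the asymptotic dimension is at most $n$.
\end{Remark}

The linear dependence on $r$ has two further consequences. Call $K$ a \textbf{Lipschitz extensor} of $X$ if, for some $C'$, every $\mu$-Lipschitz map from a subset of $X$ to $K$ has a $C'\mu$-Lipschitz extension. Problem 4.3 of \cite{BDHM} asks whether the Assouad--Nagata dimension of $X$ is at most $n$ when $S^n$ is a Lipschitz extensor of $X$.

At the small scale, call a cover uniform if its Lebesgue number is positive. Following Isbell \cite{Is}, write $\Delta d(M)\le n$ if every uniform cover of $M$ has a uniform refinement of dimension at most $n$. Write $\delta d(M)\le n$ if every finite uniform cover has one.

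\begin{Corollary}
\begin{itemize}
\item[a.] $S^1$ is a Lipschitz extensor of the graph $X$ of Theorem \ref{graph}, although $X$ has infinite Assouad--Nagata dimension.
\item[b.] There is a metric space $M$ with $\delta d(M)\le1$ and $\Delta d(M)=\infty$.
\end{itemize}
\end{Corollary}

\begin{proof}
For each $m$ there is $0<\kappa_m\le1$ with the following property. Every $m$-element cover of $X$ with Lebesgue number at least $\ell$ has a refinement of dimension at most $1$ with Lebesgue number at least $\kappa_m\ell$. For large $\ell$ this follows from Theorem \ref{graph} and Lemma \ref{covers}. For bounded $\ell$ the cover by singletons works.

a) By \cite[Corollary 3.4]{BDHM}, this property for $m=3$ is equivalent to $S^1$ being a Lipschitz extensor. Assouad--Nagata dimension is at least asymptotic dimension.

b) Let $M$ be the disjoint union of the spaces $(X,\min(d/k,1))$, $k\ge1$, with different copies at distance $1$. Consider an $m$-element cover with Lebesgue number at least $\epsilon<1$. Refining it on each copy separately gives a refinement of dimension at most $1$ with Lebesgue number at least $\kappa_m\epsilon$. Now suppose the cover by balls of radius $1/4$ has a refinement of dimension at most $n$ with Lebesgue number at least $\epsilon$, where $0<\epsilon<1$. On the $k$-th copy it gives a cover of $X$ of dimension at most $n$, mesh at most $k/2$, and Lebesgue number at least $\epsilon k$. This contradicts $\asdim(X)=\infty$.
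\end{proof}

\section{Maps to lines and trees}

To pass from graphs to groups we need two Hurewicz-type estimates. A \textbf{slab} of width $w$ of a function $h\colon X\to\ZZ$ is a set $h^{-1}([a,a+w])$.

\begin{Proposition}\label{slabs}
Let $h\colon X\to\ZZ$ be $1$-Lipschitz. If for each $w$ the family of slabs of width $w$ has $\rdim\le n$, then $\rdim(X)\le n+1$.
\end{Proposition}

\begin{proof}
Fix $m,r$ and put $w=(m^2+1)(r+1)$. Let $O_k=h^{-1}([kw,(k+1)w))$ and $W_k=O_{k-1}\cup O_k$. Choose $s$ so that all $O_k$ are in $P_n(m^2,r,s)$. Then choose $s'$ so that all $W_k$ are in $P_n(m,r+2s,s')$.

Given an $m$-coloring $c$, let $c_k$ be an $s'$-shift of $c|W_k$ with at most $n+1$ colors on sets of diameter at most $r+2s$. On $O_k$ the pair $(c_k,c_{k+1})$ is an $m^2$-coloring. Let $(a,b)$ be an $s$-shift of it with at most $n+1$ values on sets of diameter at most $r$. Number the pairs of colors from $1$ to $m^2$. If $x\in O_k$ and $(a(x),b(x))$ has number $j$, put
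\[
c'(x)=\begin{cases}a(x)&\text{if }h(x)<kw+j(r+1),\\ b(x)&\text{otherwise.}\end{cases}
\]
Then $c'$ is an $(s+s')$-shift of $c$.

Let $\diam(T)\le r$. Suppose $T\subset O_k$. Then $T$ carries at most $n+1$ pairs, and at most one threshold $kw+j(r+1)$ separates values of $h$ on $T$. So $c'$ has at most $n+2$ values on $T$. Suppose instead that $T$ meets both $O_{k-1}$ and $O_k$. Then $c'=b$ on $T\cap O_{k-1}$ and $c'=a$ on $T\cap O_k$. Hence $c'(T)\subset c_k(N_s(T)\cap W_k)$, which has at most $n+1$ elements.
\end{proof}

\begin{Proposition}\label{trees}
Let $f$ be a $1$-Lipschitz map from a connected graph $X$ to a tree. If the family of fibers of $f$, with the metric of $X$, has $\rdim\le n$, then $\rdim(X)\le n+1$.
\end{Proposition}

\begin{proof}
We first show by induction on $k$ that the family of preimages of $k$-balls has $\rdim\le n$. The case $k=0$ is the hypothesis. Fix $m,r$ and put
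\[
W=f^{-1}(B(v,k+1)),\quad W'=f^{-1}(B(v,k)),\quad Z=W\cap N_{3r}(W'),\quad Y=W\setminus Z.
\]
A path joining points of $Y$ in different fibers must meet $W'$, so such points are more than $3r$ apart. By Lemma \ref{perm}a,b we have $Y\in P_n(m,3r,s)$ with $s$ independent of $v$. The nearest point projections $Z\to W'$ are coarse embeddings with common control functions, so the family of sets $Z$ has $\rdim\le n$. Lemma \ref{perm}c completes the induction.

Now root the tree and let $h(x)$ be the depth of $f(x)$. Given $r$, divide the slab $h^{-1}([a,a+w])$ according to the ancestor of $f(x)$ at depth $\max(a-r,0)$. The resulting sets are more than $r$ apart, and each lies in the preimage of a $(w+r)$-ball. By Lemma \ref{perm}a,b, Proposition \ref{slabs} applies.
\end{proof}

\begin{Corollary}\label{hnn}
Let $B$ be a finitely generated group. Let $E$ be an HNN extension of $B$, or the direct product of $B$ and a finitely generated free group. Then $\rdim(E)\le\rdim(B)+1$.
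\end{Corollary}

\begin{proof}
The map $g\mapsto gB$ sends a Cayley graph of $E$ to the Bass--Serre tree, or to the Cayley tree of the free factor. It is $1$-Lipschitz for the natural generators. Its fibers are mutually isometric and coarsely equivalent to $B$.
\end{proof}

\section{Small cancellation groups}

In this section we place the expanders in a Cayley graph in such a way that spheres about the identity remain one-dimensional.

\subsection{The group}
Put $\lambda=1/100$. Choose graphs $G_1,G_2,\dots$ as in Proposition \ref{expanders} whose girths satisfy
\[
g_1\ge200,\qquad g_{i+1}\ge10^5\diam(G_i).
\]
All these conditions are decidable, so an exhaustive search produces a recursive sequence. The degrees and the ratios $\diam(G_i)/g_i$ are bounded, and $1<\lfloor\lambda g_i\rfloor<\lfloor\lambda g_{i+1}\rfloor$.

Under these hypotheses, Osajda \cite[Theorem 2.7 and Remark 2.8]{Os} provides a recursive reduced labelling of $\bigsqcup G_i$ by a finite alphabet $S$ with the following property. The label of a path of length at least $\lambda g_i$ in $G_i$ is not the label of any other path in $\bigsqcup G_i$. Here paths have no backtracking. Let
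\[
\Gamma=\langle S\mid\text{labels of simple cycles in }\textstyle\bigsqcup G_i\rangle,
\]
and identify $\Gamma$ with its Cayley graph. A \textbf{relator} is the image $R$ of a label-preserving map $G_i\to\Gamma$, and we put $g(R)=g_i$. We use four facts.

\begin{itemize}
\item[S1.] Relators are isometrically embedded and convex \cite[Lemma 2.15]{GS}.
\item[S2.] A path contained in two different relators $R,R'$ has length less than $\lambda\min(g(R),g(R'))$. Otherwise its label would occur in only one place, and the two label-preserving maps would coincide.
\item[S3.] Every simple cycle in $\Gamma$ bounds a diagram $D$, homeomorphic to a disc, with the following properties \cite[Lemma 2.4]{GS}. The boundary of each face $F$ maps onto a simple cycle in a relator $R_F$, and each interior arc of $\partial F$ has length less than $\lambda g(R_F)$. By \cite[Theorem 9.4]{MW}, such a diagram is a single face, or is a ladder, or has at least three shells.
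\item[S4.] The boundary of a face $F$ cannot consist of one geodesic and at most five paths of length at most $\lambda g(R_F)$. Otherwise its length would be at most $10\lambda g(R_F)<g(R_F)$.
\end{itemize}

In S3, a \textbf{shell} is a face bounded by one \textbf{outer arc} in $\partial D$ and at most three interior arcs. A \textbf{ladder} is a disc cut into a row of at least two faces by interior arcs, called \textbf{rungs}, with both ends on $\partial D$. The two end faces of a ladder are shells.

\subsection{Geodesics and relators}
The next lemma is a bounded projection property of a kind familiar in small cancellation theory.

\begin{Lemma}\label{three}
Let $P$ be a concatenation of at most three geodesics. Suppose its endpoints $a,b$ lie in a relator $R$ and no other vertex of $P$ does. Then $d(a,b)<2\lambda g(R)$.
\end{Lemma}

\begin{proof}
Suppose not. Then $d(a,b)\ge2$. After erasing loops, $P$ is simple and is still a concatenation of at most three geodesics. Call the interior vertices where these geodesics are joined corners; there are at most two. No edge of $P$ lies in $R$. Let $Q\subset R$ be a geodesic from $b$ to $a$, and let $D$ be a diagram for the simple cycle $PQ$.

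A face $F$ containing an interior vertex of $P$ has $R_F\ne R$. By S2, every subpath of $Q$ in $\partial F$ then has length less than $\lambda\min(g(R),g(R_F))$. In particular $\partial F$ does not contain $Q$, and $D$ is not a single face.

Consider a shell whose outer arc has no corner in its interior. By S4 the arc is not contained in $Q$. So it consists of a geodesic in $P$ and at most two subpaths of $Q$, which are short by the previous paragraph. This again contradicts S4. Hence there are at most two shells, and $D$ is a ladder whose end faces contain the two corners $x,y$ in the interiors of their outer arcs.

The vertices $x,y$ divide $\partial D$ into the middle geodesic of $P$ and an arc $\sigma\supset Q$. Every rung joins these two arcs. So every face $F$ touches the middle geodesic, has $R_F\ne R$, and meets $\sigma$ in a subarc. None of these subarcs is contained in $Q$. For the end faces this is because $x,y\notin R$, and for the others it follows from S4. Therefore $Q$ is covered by at most two of the subarcs, each meeting it in length less than $\lambda g(R)$. This is a contradiction.
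\end{proof}

Fix a spanning tree of $\Gamma$ in which the path $[1,x]$ from the identity to any $x$ is a geodesic. Call $|x|=d(1,x)$ the \textbf{height} of $x$. For a relator $R$, the set $[1,x]\cap R$ is empty or a segment, by S1. Let $\ell_R(x)$ be its length, or $0$ if it is empty, and put
\[
R^+=\{x\in R:\ell_R(x)\ge g(R)/3\}.
\]

\begin{Corollary}\label{proj}
Let $R$ be a relator, $g=g(R)$, and let $\pi\colon\Gamma\to R$ be a nearest point projection.
\begin{itemize}
\item[a.] If a geodesic from $z$ to $z'$ misses $R$, then $d(\pi z,\pi z')<2\lambda g$. If it meets $R$, then its first and last vertices in $R$ are at distance less than $2\lambda g$ from $\pi z$ and $\pi z'$, respectively.
\item[b.] If $\ell_R(x)\ge g/3$ and $d(\pi x,\pi y)\le2\lambda g$, then $\ell_R(y)>g/5$.
\item[c.] If $R'\ne R$ is a relator with $g(R')\ge g$, then $d(R^+,R'^+)>\lambda g$.
\end{itemize}
\end{Corollary}

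\begin{proof}
a) Join $z$ and $z'$ to their projections by geodesics and apply Lemma \ref{three}.

b) By a, $|\ell_R(z)-d(\pi1,\pi z)|<4\lambda g$ for every $z$. Hence $\ell_R(y)>g/3-10\lambda g>g/5$.

c) Suppose $x\in R^+$, $y\in R'^+$ and $d(x,y)\le\lambda g$. Then $d(y,\pi y)\le\lambda g$ and $d(\pi x,\pi y)\le2\lambda g$. By a and b, $[1,y]\cap R$ has length greater than $g/5$ and ends within $3\lambda g$ of $y$. A terminal segment of $[1,y]$ of length at least $g/3$ lies in $R'$. The two segments overlap in length at least $g/5$, contrary to S2.
\end{proof}

\begin{Lemma}\label{ladder}
Let $x,y$ be adjacent, and suppose the last common vertex $v$ of $[1,x]$ and $[1,y]$ is different from both. Let $[v,x]$ be the terminal segment of $[1,x]$ starting at $v$.
\begin{itemize}
\item[a.] $[v,x]$ is divided into consecutive segments $I_j$ such that $I_j$ lies in a relator $R_j$ and has length at least $g(R_j)/3$.
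\item[b.] If a relator $R$ contains a subsegment of $[v,x]$ of length at least $2\lambda g(R)$, then $\ell_R(x)\ge g(R)/3$.
\end{itemize}
\end{Lemma}

\begin{proof}
a) Take a diagram for the simple cycle formed by $[v,x]$, the edge $xy$, and $[v,y]$. By S4, the outer arc of a shell contains either $v$ in its interior or the edge $xy$. So the diagram is a single face, or a ladder whose rungs join $[v,x]$ to $[v,y]$. Each face $F$ is thus bounded by a segment of $[v,x]$, a segment of $[v,y]$, and two connecting paths. A connecting path is the point $v$, a rung, or the edge $xy$, so it has length at most $\lambda g(R_F)$. The lengths of the two segments are differences of heights, and hence differ by at most $2\lambda g(R_F)$. Their sum is at least $(1-2\lambda)g(R_F)$. So each is at least $(\frac12-2\lambda)g(R_F)\ge g(R_F)/3$.

b) If $R$ is none of the $R_j$, then by S2 it contains no $I_j$. The subsegment is then covered by two of the $I_j$, each meeting it in length less than $\lambda g(R)$, which is impossible. So $R=R_j$ for some $j$.
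\end{proof}

\subsection{The dimension of the corona}

\begin{Proposition}\label{annuli}
For every $w$, the family of slabs of width $w$ of the height function on $\Gamma$ has $\rdim\le1$.
\end{Proposition}

\begin{proof}
Fix $m,r$ and choose $i$ with $\delta:=\diam(G_i)\ge\max(3r,w)$. Call a relator small if it is a copy of some $G_j$ with $j\le i$, and large otherwise. Small relators have diameter at most $\delta$, and large ones have girth at least $10^5\delta$. By Lemma \ref{perm}a it suffices to treat the slabs $A=\{x:h\le|x|\le h+\delta\}$. If $h\le10\delta$, then $\diam(A)\le22\delta$ and there is nothing to prove. So assume $h_0:=h-10\delta>0$, and put
\[
Z=A\cap\bigcup_{R\text{ large}}N_{11\delta}(R^+),\qquad Y=A\setminus Z.
\]
We will construct a $(1,\delta,25\delta)$-partition of $Y$.

For $|z|\ge h_0$ let $z^*$ be the vertex of $[1,z]$ of height $h_0$. Let $L$ be the set of $x\in N_\delta(Y)$ that have a neighbor $y$ with $x^*\ne y^*$. The heights of points of $L$ lie in $[h_0+9\delta,h_0+12\delta]$. Lemma \ref{ladder} applies to each $x\in L$, with $|v|<h_0$.

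\textbf{Claim}: every $3\delta$-component of $L$ has diameter at most $23\delta$.

Let $x\in L$. Choose a segment $I_j$ containing the vertex of $[1,x]$ of height $h_0+2\delta$, and put $R=R_j$. The upper end of $I_j$ lies in $R^+$. It is within $10\delta$ of $x$, hence within $11\delta$ of $Y$. By the definition of $Y$, the relator $R$ is small. So all heights on $R$ lie in $[h_0+\delta,h_0+3\delta]$. Also $\ell_R(x)\ge g(R)/3$.

Suppose $z,z'\in L$, $d(z,z')\le3\delta$, and $\ell_R(z)\ge g(R)/3$. A geodesic from $z$ to $z'$ stays at height at least $h_0+6\delta$, so it misses $R$. Corollary \ref{proj}a,b gives $\ell_R(z')>g(R)/5$. The segment $[1,z']\cap R$ lies above height $h_0$, so Lemma \ref{ladder}b improves this to $\ell_R(z')\ge g(R)/3$. By induction along chains, $[1,z]$ meets $R$ for every $z$ in the $3\delta$-component of $x$. That component therefore lies in $N_{11\delta}(R)$, and the claim follows.

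For each $3\delta$-component $K$ of $L$, take $Y\cap N_\delta(K)$ as a part. Divide $Y\setminus N_\delta(L)$ into parts according to the value of $z^*$. Parts of the first kind have diameter at most $25\delta$, and parts of the second kind at most $22\delta$. Let $T\subset Y$ have diameter at most $\delta$. Then $T$ meets at most one part of the first kind. If $z,z'\in T\setminus N_\delta(L)$, a geodesic between them lies in $B(z,\delta)\subset N_\delta(Y)$ and avoids $L$. Hence $z^*=z'^*$, and $T$ meets at most one part of the second kind. This gives the partition, so $Y\in P_1(m,3r,25\delta)$.

Put $\rho=3r+50\delta\le51\delta$. By Corollary \ref{proj}c, the sets $N_{11\delta}(R^+)$ for large $R$ are at mutual distances greater than $1000\delta-22\delta>3\rho$. By S1 they coarsely embed in the graphs $G_j$, with control functions depending only on $\delta$. Proposition \ref{key} and Lemma \ref{perm}a,b give $Z\in P_1(m,3\rho,s')$ with $s'$ independent of $h$. Lemma \ref{perm}c finishes the proof.
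\end{proof}

\begin{Theorem}\label{fg}
The finitely generated, recursively presented group $\Gamma$ satisfies $\asdim(\Gamma)=\infty$ and $\dim(\nu(\Gamma))\le2$.
\end{Theorem}

\begin{proof}
The graphs $G_i$ embed isometrically in $\Gamma$, so the counting argument of Theorem \ref{graph} gives $\asdim(\Gamma)=\infty$. The bound on the corona follows from Propositions \ref{annuli}, \ref{slabs} and \ref{dictionary}.
\end{proof}

\section{Finitely presented groups}

Higman's embedding theorem \cite{Hi} says that every finitely generated, recursively presented group embeds in a finitely presented group. It gives no control on dimension. We obtain control by repeating its last step, the ``rope trick'', with Mihailova's fiber product as the auxiliary subgroup. Both constructions are described in \cite[Chapter IV]{LS}.

\begin{Proposition}\label{higman}
Every finitely generated, recursively presented group $\Lambda$ embeds in a finitely presented group $E$ with $\rdim(E)\le\rdim(\Lambda)+4$.
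\end{Proposition}

\begin{proof}
Write $\Lambda=F/N$ with $F$ free on a finite set $S$, and let $q\colon F\to\Lambda$ be the quotient map. Embed $\Lambda$ in a finitely presented group. After adding generators, that group has a finite presentation $F'/N'$ in which the basis of $F'$ contains $S$ and $F\cap N'=N$. The subgroup
\[
P=\{(a,b)\in F'\times F':a^{-1}b\in N'\}
\]
is generated by the pairs $(x,x)$ for basis elements $x$ and the pairs $(w,1)$ for defining relators $w$. Hence
\[
L=\langle F'\times F',\,t\mid tpt^{-1}=p\ \ (p\in P)\rangle
\]
is finitely presented.

Identify $F$ with $F\times1$. Since $F\cap P=N$, Britton's lemma shows that $K=\langle F,tFt^{-1}\rangle\le L$ is the amalgam $F*_NF$. So there is a homomorphism $\varphi\colon K\to\Lambda$ that equals $q$ on $F$ and is trivial on $tFt^{-1}$. The group $\Lambda$ embeds in the HNN extension
\[
E=\langle L\times\Lambda,\,u\mid u(k,1)u^{-1}=(k,\varphi(k))\ \ (k\in K)\rangle.
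\]

To see that $E$ is finitely presented, take a second copy $\bar S$ of $S$ to generate $\Lambda$. Keep the relations of $L$, the commutation relations between $\bar S$ and the generators of $L$, and the relations involving $u$ for $k\in S\cup tSt^{-1}$. For a word $w\in N$ we have $w(S)=t\,w(S)\,t^{-1}$ in $L$. Conjugating by $u$ gives $w(S)\,w(\bar S)=t\,w(S)\,t^{-1}$, so $w(\bar S)=1$. Thus the relations of $\Lambda$ follow from the finitely many that we kept.

Finally, $L\times\Lambda$ is an HNN extension of $F'\times F'\times\Lambda$. So $E$ is obtained from $\Lambda$ by four operations of the kind covered by Corollary \ref{hnn}.
\end{proof}

Applying this to $\Gamma$, and recalling that asymptotic dimension is monotone under passage to subgroups, we obtain the following.

\begin{Theorem}\label{fp}
There is a finitely presented group $E$ with $\asdim(E)=\infty$ and $\dim(\nu(E))\le6$.
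\end{Theorem}

\section{Large scale absolute extensors and decomposition complexity}

We finish by enlarging the class of spaces for which spheres do detect asymptotic dimension. A family $\XX$ is \textbf{$R$-decomposable} over a family $\YY$ if each member of $\XX$ is a union of two sets, each of which is a union of members of $\YY$ at mutual distances at least $R$.

\begin{Definition}[\cite{DZ}]
$X$ has \textbf{straight finite decomposition complexity} if for every sequence $R_1<R_2<\cdots$ there are families $\XX_0=\{X\},\XX_1,\dots,\XX_k$ of subspaces such that $\XX_{j-1}$ is $R_j$-decomposable over $\XX_j$ for each $j$, and $\XX_k$ is uniformly bounded.
\end{Definition}

This class contains the spaces of finite asymptotic dimension, those with asymptotic property C, and those of finite decomposition complexity \cite{DZ}.

\begin{Theorem}\label{sfdc}
If $X$ has straight finite decomposition complexity and $n\ge0$, then the following conditions are equivalent:
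\begin{itemize}
\item[a.] $S^n$ is a large scale absolute extensor of $X$.
\item[b.] $\asdim(X)\le n$.
\end{itemize}
In particular, $\dim(\nu(X))=\asdim(X)$ if $X$ is also proper and unbounded.
\end{Theorem}

\begin{proof}
b)$\implies$a) holds for all spaces, since $\rdim\le\asdim$.

a)$\implies$b). Call a family of subspaces $r$-good if its members have $(n+1)$-colorings in which the $r$-components of the color classes are uniformly bounded. Given $r$, put $r'=2(n+1)r$. By Proposition \ref{dictionary} and Lemma \ref{perm}a there is $s$ such that all subspaces of $X$ are in $P_n(2n+2,r',s)$. Put $\Phi(r)=r'+2s+1$. We claim that a family which is $\Phi(r)$-decomposable over a $\Phi(r)$-good family is $r$-good.

Use separate sets of colors on the two sets of the decomposition. Each member then has a $(2n+2)$-coloring whose color classes have uniformly bounded $(r'+2s)$-components. Take an $s$-shift with at most $n+1$ colors on sets of diameter at most $r'$. A monochromatic $r'$-chain of the shift stays within $s$ of a monochromatic $(r'+2s)$-chain of the original coloring. So the $r'$-components of the new color classes form an $(n,r',D)$-partition, with $D$ uniform over the family.

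Let $\sigma_j(x)$ be the set of parts meeting $B(x,jr)$. Since $|\sigma_0(x)|=1$ and $|\sigma_{n+1}(x)|\le n+1$, there is a least $j\in\{0,\dots,n\}$ with $\sigma_j(x)=\sigma_{j+1}(x)$. Give $x$ the color $j$. If $x,y$ both have color $j$ and $d(x,y)\le r$, then $\sigma_j(y)\subset\sigma_{j+1}(x)=\sigma_j(x)$, and symmetrically. So $\sigma_j$ is constant on each $r$-component of color $j$, and such a component lies in the $nr$-neighborhood of one part. This proves the claim.

Now fix $r$, put $R_0=r$ and $R_j=\Phi(R_{j-1})$, and take families $\XX_0,\dots,\XX_k$ as in the definition. The bounded family $\XX_k$ is $R_k$-good. By the claim and downward induction, $\{X\}$ is $r$-good. The $r$-components of the color classes form an $(n,r,D)$-partition for some $D$. Hence $\asdim(X)\le n$.
\end{proof}

The examples in this paper contain expanders, so none of them has property A. We do not know whether $\dim(\nu(X))=\asdim(X)$ for all unbounded spaces of bounded geometry with property A. By Theorem \ref{sfdc}, a counterexample would separate property A from straight finite decomposition complexity. We also do not know whether the bounds $2$ and $6$ for groups can be lowered.

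\begin{thebibliography}{99}

\bibitem{ALNRRV} S. Arora, L. Lov\'asz, I. Newman, Y. Rabani, Y. Rabinovich and S. Vempala, \emph{Local versus global properties of metric spaces}, SIAM J. Comput. 41 (2012), 250--271.

\bibitem{BCZ} T. Banakh, O. Chervak and L. Zdomskyy, \emph{On character of points in the Higson corona of a metric space}, arXiv:1206.0626.

\bibitem{BD} G. Bell and A. Dranishnikov, \emph{On asymptotic dimension of groups}, Algebr. Geom. Topol. 1 (2001), 57--71.

\bibitem{BDHM} N. Brodskiy, J. Dydak, J. Higes and A. Mitra, \emph{Assouad--Nagata dimension via Lipschitz extensions}, Israel J. Math. 171 (2009), 405--423. Numbering as in arXiv:math/0601226.

\bibitem{Dr} A. Dranishnikov, \emph{Asymptotic topology}, Russian Math. Surveys 55 (2000), 1085--1129; arXiv:math/9907192.

\bibitem{DKU} A. Dranishnikov, J. Keesling and V. Uspenskij, \emph{On the Higson corona of uniformly contractible spaces}, Topology 37 (1998), 791--803.

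\bibitem{DZ} A. Dranishnikov and M. Zarichnyi, \emph{Asymptotic dimension, decomposition complexity, and Haver's property C}, Topology Appl. 169 (2014), 99--107.

\bibitem{DM} J. Dydak and A. J. Mitra, \emph{Large scale absolute extensors}, arXiv:1304.5987.

\bibitem{GS} D. Gruber and A. Sisto, \emph{Infinitely presented graphical small cancellation groups are acylindrically hyperbolic}, Ann. Inst. Fourier 68 (2018), 2501--2552; arXiv:1408.4488.

\bibitem{Hi} G. Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961), 455--475.

\bibitem{Is} J. R. Isbell, \emph{On finite-dimensional uniform spaces}, Pacific J. Math. 9 (1959), 107--121.

\bibitem{Kr} M. Krivelevich, \emph{Finding and using expanders in locally sparse graphs}, SIAM J. Discrete Math. 32 (2018), 611--623.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

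\bibitem{MW} J. P. McCammond and D. T. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. 84 (2002), 599--644.

\bibitem{MN} M. Mendel and A. Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. 164 (2015), 1471--1548.

\bibitem{Os} D. Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. 225 (2020), 159--191; arXiv:1406.5015.

\bibitem{Si} J. Siegert, \emph{Relating asymptotic dimension to Ponomarev's cofinal dimension via coarse proximities}, arXiv:2205.08238.

\bibitem{Sl} L. Sledd, \emph{Assouad--Nagata dimension of finitely generated $C'(1/6)$ groups}, arXiv preprint.

\bibitem{ZD} Y. Zhao and Z. Dong, \emph{A locally reflexive and nonexact reduced group $C^*$-algebra}, arXiv:2612.04945.

\end{thebibliography}

\end{document}
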